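\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\lft}{\operatorname{left}}
\newcommand{\rgt}{\operatorname{right}}
\newcommand{\acc}{\mathit{acc}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Read}{\textnormal{\textsc{Read}}}

\title{Hardness of Exact Shortest Paths in Near-Linear MPC\\ and the Congested Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove conditional lower bounds for shortest paths in the near-linear and super-linear memory regimes of the massively parallel computation (MPC) model. The standard source of hardness in MPC is the 1-vs-2 cycles conjecture. Its instances fit on one near-linear machine, so it has been regarded as a statement about sublinear memory only.

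We show that the conjecture governs the larger regimes as well. It implies that computing the distance between two given vertices of an unweighted undirected $n$-vertex graph takes $\Omega(\log\log n)$ rounds, even with polynomially many machines of memory $n^{2-\delta}$, for any constant $\delta>0$. We make no structural assumption on the algorithm. The bound also holds in the Congested Clique, for $(1+\epsilon)$-approximation with $\epsilon=2^{-(\log n)^{\Omega(1)}}$, and for directed reachability and bipartite perfect matching.

The proof embeds $\Theta(\log N/\log\log N)$ steps of pointer chasing on $N$ elements into a graph with only about $\sqrt N$ vertices. It combines the interpolation method of Cook and Mertz with a convexity test, which verifies a guessed value without storing it.
\end{abstract}

\section{Introduction}

In the massively parallel computation (MPC) model \cite{KSV10,GSZ11,BKS17}, the input is spread over machines with $S$ words of memory each, and the cost of an algorithm is its number of communication rounds. For graphs on $n$ vertices one distinguishes the \emph{sublinear} regime $S=n^{1-\Omega(1)}$, the \emph{near-linear} regime $S=\tilde O(n)$, and the \emph{super-linear} regime $S=n^{1+\Omega(1)}$. The \emph{heterogeneous} regime \cite{FHO22} has one near-linear machine and many sublinear ones. The near-linear regime is closely related to the Congested Clique, in which each vertex is a processor and every two processors exchange $O(\log n)$ bits per round.

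\paragraph{Distance Computation in MPC.}
Near-linear memory makes \emph{approximate} distances very fast to compute. Dory and Matar \cite{DM24} obtained $(1+\epsilon)$-approximate single-source distances in unweighted undirected graphs in $\poly(\log\log n)$ rounds, for constant $\epsilon$ and with slightly super-linear total memory. Cho, Dory, Maus and de Vos \cite{CDMV26} derandomized their algorithms. For weighted graphs, Chang and Quek \cite{CQ26} obtained a constant approximation in $O(\log\log n)$ rounds. In the Congested Clique, Bui et al.\ \cite{BCC24} obtained a constant approximation in $O(\log\log\log n)$ rounds.

Exact distances have seen no such progress. With polynomially many machines they can be computed in $O(\log n)$ rounds by repeated squaring (see \cite{HLSS19}), and we know of no faster algorithm with near-linear or even $n^{1.99}$ memory. We also know of no result that rules out a constant number of rounds.

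\paragraph{Lower Bounds for the MPC Model.}
An unconditional super-constant lower bound for a problem in $\mathsf P$, against polynomially many machines of polynomial memory, would separate $\mathsf{NC}^1$ from $\mathsf P$ \cite{RVW18}. The Congested Clique has a similar barrier \cite{DKO14}. Hardness results therefore rest on the following conjecture (see \cite{RVW18,GKU19,NS22}).

\begin{conjecture}[1-vs-2 cycles]\label{conj}
For every constant $\gamma<1$, an MPC algorithm with $\poly(N)$ machines of memory $O(N^\gamma)$ needs $\Omega(\log N)$ rounds to distinguish a cycle of length $N$ from two disjoint cycles of length $N/2$.
\end{conjecture}

The conjecture implies that distances need $\Omega(\log n)$ rounds in the sublinear regime. This argument fails once a machine has memory $\tilde O(n)$, since that machine can read the cycles. Indeed, the MPC approximation algorithms above use near-linear memory in order to escape the conjecture.

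In the Congested Clique, exact \emph{all-pairs} distances are at least as hard as Boolean matrix multiplication (see \cite{KS18}). That reduction does not apply to a single pair. It also gives nothing in MPC with polynomially many machines, where a matrix product takes $O(1)$ rounds.

\begin{question}\label{question}
Can exact distances be computed in $O(1)$ rounds with near-linear memory? Does the 1-vs-2 cycles conjecture imply any lower bound for distances in this regime?
\end{question}

\subsection{Our Contribution}

We show that the conjecture rules out constant-round algorithms, for every memory size polynomially below $n^2$.

\paragraph{Single-Pair Shortest Paths.}
In the \emph{$s$-$t$ distance problem} the input is an unweighted undirected graph $G$ on $n$ vertices, together with two vertices $s$ and $t$. The output is $d_G(s,t)$.

\begin{theorem}\label{thm:main}
Assume Conjecture~\ref{conj}, and fix $\delta\in(0,1]$. Every randomized MPC algorithm for the $s$-$t$ distance problem with $\poly(n)$ machines of memory $O(n^{2-\delta})$ takes $\Omega(\log\log n)$ rounds.

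More generally, for $1/n\le\epsilon\le1/\log^2n$, every such algorithm that returns a $(1+\epsilon)$-approximation takes
\[
\Omega\left(\log\frac{\log(1/\epsilon)}{\log\log n}\right)\quad\text{rounds.}
\]
\end{theorem}

The bound is $\Omega(\log\log n)$ for $\epsilon=2^{-(\log n)^{\Omega(1)}}$, and it is super-constant for $\epsilon=(\log n)^{-\omega(1)}$. It covers the heterogeneous, near-linear and super-linear regimes. The range of memory exponents is best possible, because the whole graph fits in $O(n^2)$ words. The algorithm is used as a black box, so it need not be component-stable as in \cite{GKU19}.

\paragraph{The Congested Clique and Other Problems.}
The same reduction gives the following.

\begin{theorem}\label{thm:apps}
Assume Conjecture~\ref{conj}, and fix $\delta\in(0,1)$. Each problem below needs $\Omega(\log\log n)$ rounds in MPC with $\poly(n)$ machines of memory $O(n^{2-\delta})$. The same holds in the Congested Clique, even with messages of $n^{1-\delta}$ bits.
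\begin{enumerate}
\item The $s$-$t$ distance problem.
\item Directed $s$-$t$ reachability, and hence any approximation of directed distances.
\item Deciding whether a directed graph is acyclic, and whether it is strongly connected.
\item Deciding whether a bipartite graph has a perfect matching.
\item Deciding whether an $n\times n$ matrix with entries in $\{0,\pm1\}$ is singular, over any fixed field.
\end{enumerate}
\end{theorem}

To our knowledge, these are the first super-constant lower bounds for these problems, in either model, that follow from the conjecture. Together with \cite{BCC24}, they give a conditional exponential separation between exact and constant-approximate distances in the Congested Clique.

\paragraph{A Barrier Near $\log n$ Rounds.}
Our reduction handles a problem that appears harder than pointer chasing. In \emph{tree evaluation} \cite{CMW12} the input is a complete binary tree of height $h$. Each leaf holds a value from an alphabet of size $k$. Each internal node holds a $k\times k$ table, which determines its value from those of its children. The goal is to compute the value of the root.

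\begin{theorem}\label{thm:tree}
Fix $\delta\in(0,1]$. Suppose that the $s$-$t$ distance problem can be solved in $T(n)$ rounds with $\poly(n)$ machines of memory $O(n^{2-\delta})$. Then for some $h=\Theta(\log k/\log\log k)$, tree evaluation of height $h$ can be solved with high probability in $O(T(\lceil k^{1+\delta/4}\rceil))$ rounds, with $\poly(k)$ machines of memory $O(k^{2-\delta/2})$.
\end{theorem}

This theorem is unconditional. Here no machine can hold even one table, and we know no method asymptotically faster than evaluating the tree level by level. If that method is optimal, then exact distances need $\Omega(\log n/\log\log n)$ rounds, which nearly matches repeated squaring.

\paragraph{What Remains Open.}
From Conjecture~\ref{conj} alone we do not close the gap between $\log\log n$ and $\log n$. We also prove no lower bound for constant $\epsilon$. In particular, whether weighted distances admit a constant approximation in $O(1)$ rounds of the Congested Clique \cite{BCC24} is not settled here.

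\section{Technical Overview}

The cycle problem amounts to raising a permutation of $\Theta(N)$ elements to a high power. If we can compose $h$ maps in $O(T)$ rounds, then we can solve it in $O(T\log N/\log h)$ rounds, and the conjecture gives $T=\Omega(\log h)$. So our goal is to compose $h$ maps with one parallel batch of distance computations.

\paragraph{Storing Pointers on Edges.}
The obvious graph has a vertex for each element. A near-linear algorithm for this graph needs machines of memory at least $N$, which the conjecture does not allow. We need a graph with polynomially fewer vertices than elements.

Write an element as a pair $(y,z)$ over an alphabet of size $k=\Theta(\sqrt N)$. A map on such pairs consists of two $k\times k$ tables, and a composition of $h$ maps is a circuit of depth $h$ whose gates are tables. We evaluate this circuit by a nondeterministic program with little more than $k$ configurations, and we take its configuration graph. A configuration has room for only one argument of a gate. An \emph{edge} has two endpoints, so it has room for both. The difficulty is that all $h$ levels of the recursion must share this room.

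\paragraph{Dealing with the Left Argument via Interpolation.}
The program has one large register $R$, which holds a short vector of integers. When a gate is evaluated, $R$ has some arbitrary content $X$ left by the higher levels. We add $\mu y$ to it, where $y$ is the left argument and $\mu$ is a nonzero scalar. The register then determines the point $y+\mu^{-1}X$ on a line through $y$, over a prime field. Summing a low-degree extension of the table along this line recovers its value at $y$, whatever $X$ is.

\paragraph{Dealing with the Right Argument via Convexity.}
Treating the right argument $z$ in the same way would require a second register, and hence at least $k^2$ configurations. Instead, we guess a value $v$ for $z$, use it in the lookup, and add it to $R$, all in one step. The guess is visible to the edge, as the difference of its endpoints, but it is not stored.

It remains to verify the forgotten guess. A short hash does not suffice, because many wrong guesses would pass. We use the identity
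\begin{equation}\label{eq:convex}
\|z-v\|^2=\big(\|z\|^2+2\langle z,R\rangle\big)+\|v\|^2-2\langle z,R+v\rangle .
\end{equation}
Its three terms can be computed before, during and after the guess, respectively. Each is a small integer, and the first and last need only one coordinate of $z$ at a time. Their sum is zero exactly when $v=z$.

\paragraph{Comparison to Previous Approaches.}
The interpolation step is due to Cook and Mertz \cite{CM24}. It builds on the register programs of Ben-Or and Cleve \cite{BC92} and on catalytic computation \cite{BCK14}. Guessing the value of a child and verifying it later is the idea behind black-white pebbling algorithms for tree evaluation \cite{CMW12}, which keep the guess in memory until it is verified.

The use of strict convexity to isolate edges of a dense graph goes back to Behrend \cite{Beh46} and to Ruzsa and Szemer\'edi \cite{RS78}. Ruzsa--Szemer\'edi graphs also underlie the near-quadratic streaming lower bounds for reachability \cite{AR20,CKP21}. Those works sample hard instances together with their hidden solutions. Our reduction must build the graph in $O(1)$ rounds without knowing the solution. The new step is to run the test \eqref{eq:convex} on the same register that carries the interpolation. This brings the number of vertices down to about the square root of the table size.

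\subsection{Outline}
Section~\ref{sec:prelim} specifies the model. Section~\ref{sec:framework} turns a circuit into a graph. Section~\ref{sec:circuits} proves Theorem~\ref{thm:tree}, Section~\ref{sec:cycles} proves Theorem~\ref{thm:main}, and Section~\ref{sec:apps} proves Theorem~\ref{thm:apps}.

\subsection{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $\|\cdot\|$ is the Euclidean norm. A $(1+\epsilon)$-approximation of a distance $d$ is a value in $[d,(1+\epsilon)d]$, where $d=\infty$ is allowed.

\paragraph{The Model.}
A word has a logarithmic number of bits, and the input is initially distributed among the machines. In each round a machine performs an arbitrary local computation, and then sends and receives at most $S$ words. It keeps at most $S$ words between rounds. Algorithms take at least one round and must succeed with probability at least $2/3$ on every input. Parallel repetition boosts this to high probability (w.h.p.), meaning that the error is an arbitrarily small inverse polynomial.

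On $\poly(k)$ items, with $\poly(k)$ machines of memory $k^{\Omega(1)}$, sorting and prefix sums take $O(1)$ rounds \cite{GSZ11}. Hence so do the following tasks: making polynomially many copies of the items, summing items by key, and answering polynomially many requests for entries of a distributed table.

\paragraph{Circuits.}
A \emph{circuit} over an alphabet $\Sigma$ is a directed acyclic graph with a designated output node, which is reachable from all nodes. Each node $u$ is either an \emph{input} with a given value $\val(u)\in\Sigma$, or a \emph{gate}. A gate has two predecessors $\lft(u),\rgt(u)$ and a table $g_u:\Sigma^2\to\Sigma$. Its value is
\[
\val(u)=g_u\big(\val(\lft(u)),\val(\rgt(u))\big).
\]
The \emph{depth} of a node is the largest number of gates on a path ending at it. The depth and value of the circuit are those of its output node. In our algorithms the wiring is known to all machines, while the tables and input values are distributed.

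\section{The General Framework}\label{sec:framework}

Fix a constant $\eta\in(0,1]$, and set $C=\lceil12/\eta\rceil$ and $K=80(C+2)/\eta$. The input to the construction is a circuit of depth $h\ge1$ over an alphabet $\Sigma$ of size $k$, and a candidate value $y^*\in\Sigma$. We assume that $k$ is sufficiently large in terms of $\eta$, and that
\begin{equation}\label{eq:depth}
(\log k)^{Kh}\le k .
\end{equation}
In particular $h\le\log k$. The output is a graph in which one distance reveals whether the circuit has value $y^*$.

\subsection{Encoding the Tables}

Set
\[
a=\lceil\log k\rceil^C,\qquad r=\lceil\log k/\log a\rceil,\qquad A=\{0,\dots,a-1\}.
\]
Then $k\le a^r\le ak$ and $r\le\log k$. We identify $\Sigma$ with a subset of $A^r$, and extend every table by zero vectors to a map $A^r\times A^r\to A^r$.

Let $q$ be a prime with $ar<q\le2ar$. Then $q\le(\log k)^{C+2}$. We represent $\F_q$ by $\{0,\dots,q-1\}$, so $A\subseteq\F_q$. For a gate $u$, a coordinate $i\in[r]$ and a vector $z\in A^r$, define a polynomial over $\F_q$ by
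\begin{equation}\label{eq:lde}
P_{u,i,z}(Y_1,\dots,Y_r)=\sum_{y\in A^r}g_u(y,z)_i\ \prod_{j=1}^r\ \prod_{b\in A\setminus\{y_j\}}\frac{Y_j-b}{y_j-b}.
\end{equation}
It satisfies $P_{u,i,z}(y)=g_u(y,z)_i$ for all $y\in A^r$. Its total degree is at most $r(a-1)<q-1$. The next lemma is a form of the identity used in \cite{CM24}.

\begin{lemma}\label{lem:line}
For all $y,z\in A^r$ and $X\in\F_q^r$, the following holds in $\F_q$:
\[
-\sum_{\mu=1}^{q-1}P_{u,i,z}(y+\mu^{-1}X)=g_u(y,z)_i .
\]
\end{lemma}

\begin{proof}
The univariate polynomial $p(\lambda)=P_{u,i,z}(y+\lambda X)$ has degree less than $q-1$. The sum $\sum_{\lambda\ne0}\lambda^e$ equals $-1$ for $e=0$, and vanishes for $0<e<q-1$. Therefore $\sum_{\lambda\neq0}p(\lambda)=-p(0)$. Finally, $\mu^{-1}$ ranges over all nonzero elements of $\F_q$.
\end{proof}

\subsection{Reading a Value}

Set $\Lambda=2qh$. Our program has one global register $R\in\{0,\dots,\Lambda\}^r$. An instruction that would take $R$ outside this box makes the execution reject.

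Algorithm~\ref{alg:read} is a nondeterministic procedure that returns coordinate $i$ of $\val(u)$. Its variables $i,j,\mu,w,\acc,c$ are local to each call. Arithmetic on $R$ and $c$ is over the integers, and arithmetic on $\acc$ is in $\F_q$. The vector $\mu^{-1}R$ is computed after reducing $R$ modulo $q$.

Line~\ref{ln:guess} is a \emph{single step}. All its right-hand sides refer to the values before the step, and $v$ is not retained afterwards.

\begin{algorithm}[ht]
\caption{$\Read(u,i)$}\label{alg:read}
\begin{algorithmic}[1]
\State \textbf{if} $u$ is an input \textbf{then return} $\val(u)_i$\label{ln:input}
\State $\acc\gets0$
\For{$\mu=1$ \textbf{to} $q-1$}
  \State \textbf{for} $j=1$ \textbf{to} $r$: \ $w\gets\Read(\lft(u),j)$; \ $R_j\gets R_j+(\mu w\bmod q)$\label{ln:add}
  \State $c\gets0$
  \State \textbf{for} $j=1$ \textbf{to} $r$: \ $w\gets\Read(\rgt(u),j)$; \ $c\gets c+w^2+2wR_j$\label{ln:before}
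  \State \textbf{guess} $v\in A^r$: \ $(\acc,\,c,\,R)\gets\big(\acc-P_{u,i,v}(\mu^{-1}R),\ c+\|v\|^2,\ R+v\big)$\label{ln:guess}
  \State \textbf{for} $j=1$ \textbf{to} $r$: \ $w\gets\Read(\rgt(u),j)$; \ $c\gets c-2wR_j$; \ $R_j\gets R_j-w$\label{ln:after}
  \State \textbf{if} $c\ne0$ \textbf{then reject}\label{ln:test}
  \State \textbf{for} $j=1$ \textbf{to} $r$: \ $w\gets\Read(\lft(u),j)$; \ $R_j\gets R_j-(\mu w\bmod q)$\label{ln:sub}
\EndFor
\State \textbf{return} $\acc$
\end{algorithmic}
\end{algorithm}

The \emph{main program} starts with $R=0$. For $i=1,\dots,r$ it calls $\Read(u^*,i)$, where $u^*$ is the output node, and rejects if the result differs from $y^*_i$. If all $r$ tests pass, it accepts.

\subsection{Selecting Edges}

A \emph{frame} consists of a position in the code and values for the six local variables. Each of $i,j,\mu,w,\acc$ has at most $q$ possible values. Since $w<q$ and $R_j\le\Lambda$, every execution satisfies
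\[
|c|\le r(2q^2+2q\Lambda)\le6rh\,q^2\le q^3,
\]
where the last inequality uses $q>ar\ge6hr$. We therefore restrict $c$ to $[-q^3,q^3]$.

A \emph{configuration} consists of a value of $R$ and a stack of at most $h+2$ frames. The bottom frame belongs to the main program, and the others belong to the active calls of $\Read$. The node $u$ of a call is not stored. The code positions in the frames below it specify a sequence of left and right moves from $u^*$, and this sequence determines $u$.

A \emph{step} is an assignment, a test, a call, a return, or an execution of line~\ref{ln:guess}. An accepting execution ends with an empty stack. A configuration with an empty stack is its own unique successor. Configurations that reject or are malformed have no successor.

Set $\ell=q^{9h}$. The directed graph $D$ has a vertex $(\tau,\kappa)$ for each time $\tau\in\{0,\dots,\ell\}$ and each configuration $\kappa$. It has an arc from $(\tau,\kappa)$ to $(\tau+1,\kappa')$ whenever $\kappa'$ is a possible successor of $\kappa$. The vertex $s$ is the initial configuration at time $0$. The vertex $t$ is the configuration with an empty stack and $R=0$ at time $\ell$. Finally, $G$ is the undirected graph obtained from $D$ by ignoring directions.

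\subsection{Implementation and Round Complexity}

\begin{lemma}\label{lem:impl}
The graphs $D$ and $G$ can be constructed in $O(1)$ rounds, using $\poly(k)$ machines of memory $O(k)$.
\end{lemma}

\begin{proof}
We first tabulate $P_{u,i,z}(Y)$ for all gates $u$ and all $i\in[r]$, $z\in A^r$ and $Y\in\F_q^r$. The circuit has fewer than $2^{h+1}\le2k$ nodes, and $q^r\le a^{2r}=\poly(k)$. So there are $\poly(k)$ values to compute. By \eqref{eq:lde}, each is a sum of $a^r$ terms. Each term is a coordinate of one table entry, multiplied by a coefficient that depends only on the indices. We assign a machine to each term, fetch the table entries, and sum by key.

By Lemma~\ref{lem:size} below, $D$ has $\poly(k)$ vertices. We assign a machine to each ordered pair of them. Only lines~\ref{ln:input} and~\ref{ln:guess} access the distributed data. In line~\ref{ln:guess}, the guess $v$ must be the difference of the two register values. Hence the presence of an arc is determined by its endpoints, the wiring, $y^*$, and at most one input value or tabulated value. The machine fetches this value and decides.
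\end{proof}

\subsection{Analysis of the Size}

\begin{lemma}\label{lem:size}
The graph $D$ has at most $k^{1+\eta}$ vertices, and $\ell\le(\log k)^{Kh}$.
\end{lemma}

\begin{proof}
We have
\[
\Lambda+1\le4arh+1\le5a\log^2k\le a^{1+3/C}\le a^{1+\eta/4}.
\]
So the register takes at most $(a^r)^{1+\eta/4}\le(ak)^{1+\eta/4}\le k^{1+\eta/2}$ values, since $a$ is polylogarithmic in $k$.

There are $O(q^5\cdot q^3)\le q^9$ frames. Hence there are at most $(q^9+1)^{h+2}\le q^{30h}$ stacks. There are $\ell+1\le q^{10h}$ times. By the choice of $K$ and by \eqref{eq:depth},
\[
q^{40h}\le(\log k)^{40(C+2)h}=\big((\log k)^{Kh}\big)^{\eta/2}\le k^{\eta/2}.
\]
Multiplying the bounds gives the first claim. For the second, $\ell\le(\log k)^{9(C+2)h}\le(\log k)^{Kh}$.
\end{proof}

\subsection{Analysis of the Distance}

We first show that $\Read$ never returns a wrong answer. It is essential that this holds for \emph{every} initial content of the register, because line~\ref{ln:after} makes recursive calls while $R$ contains an unverified guess.

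\begin{lemma}\label{lem:sound}
Consider an execution of $\Read(u,i)$ that starts with any $R=X\in\{0,\dots,\Lambda\}^r$ and returns. Then it returns $\val(u)_i$ and ends with $R=X$. Moreover, if $u$ is a gate, then every guess in line~\ref{ln:guess} of this call equals $\val(\rgt(u))$.
\end{lemma}

\begin{proof}
We use induction on the depth of $u$. The claim is immediate for an input. Let $u$ be a gate, and write $y=\val(\lft(u))$ and $z=\val(\rgt(u))$. All recursive calls in the execution return. By the induction hypothesis, each of them returns the requested coordinate of $y$ or $z$ and leaves $R$ unchanged.

Consider an iteration $\mu$ that starts with $R=X$. After line~\ref{ln:add} the register holds the vector $X'$ given by $X'_j=X_j+(\mu y_j\bmod q)$. After line~\ref{ln:before} we have
\[
c=\|z\|^2+2\langle z,X'\rangle.
\]
Let $v$ be the guess in line~\ref{ln:guess}. That line adds $\|v\|^2$ to $c$ and sets $R=X'+v$. When line~\ref{ln:after} reaches coordinate $j$, it has changed only earlier coordinates of $R$, so it subtracts $2z_j(X'_j+v_j)$ from $c$. Thus at line~\ref{ln:test},
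\[
c=\|z\|^2+2\langle z,X'\rangle+\|v\|^2-2\langle z,X'+v\rangle=\|z-v\|^2,
\qquad R=X'+v-z .
\]
The execution does not reject, so $v=z$ and $R=X'$. Line~\ref{ln:sub} then restores $R=X$.

It follows that every iteration starts and ends with $R=X$, and guesses $z$. Over $\F_q$ we have $\mu^{-1}X'=y+\mu^{-1}X$. Hence iteration $\mu$ subtracts $P_{u,i,z}(y+\mu^{-1}X)$ from $\acc$. By Lemma~\ref{lem:line}, the returned value is $g_u(y,z)_i=\val(u)_i$.
\end{proof}

Next we show that correct guesses keep the register inside its box.

\begin{lemma}\label{lem:complete}
Let $u$ have depth $d$, and let $X\in\{0,\dots,\Lambda-2qd\}^r$. Exactly one execution of $\Read(u,i)$ that starts with $R=X$ returns.
\end{lemma}

\begin{proof}
We use induction on $d$. The case $d=0$ is immediate. For $d>0$, Lemma~\ref{lem:sound} shows that a returning execution must always guess $z=\val(\rgt(u))$. Make these guesses.

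Between recursive calls, each coordinate $R_j$ then equals $X_j$, or $X_j+(\mu y_j\bmod q)$, or $X_j+(\mu y_j\bmod q)+z_j$, where $y=\val(\lft(u))$. All three values lie in $[0,\Lambda-2q(d-1)]$. So no instruction of this call leaves the box. By the induction hypothesis, each recursive call has exactly one returning execution. By Lemma~\ref{lem:sound}, that execution returns the correct coordinate and restores $R$. Every test in line~\ref{ln:test} passes, since $c=\|z-z\|^2=0$.
\end{proof}

\begin{lemma}\label{lem:distance}
If the circuit has value $y^*$, then $D$ has exactly one path from $s$ to $t$, and $d_G(s,t)=\ell$. Otherwise $D$ has no such path, and $d_G(s,t)\ge\ell+2$.
\end{lemma}

\begin{proof}
A call of $\Read$, and also the main program, makes $O(rq)$ steps of its own and $O(rq)$ calls. Their total is at most $q^3$. By induction on the depth, every execution has at most $q^{3(h+2)}\le\ell$ steps.

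By Lemma~\ref{lem:sound}, an accepting execution ends with $R=0$. Therefore the paths from $s$ to $t$ in $D$ correspond bijectively to the accepting executions. By Lemmas~\ref{lem:sound} and~\ref{lem:complete}, applied with $X=0$, there is exactly one such execution if the circuit has value $y^*$, and there is none otherwise.

Every edge of $G$ changes the time by exactly one. So a path from $s$ to $t$ that traverses $b$ arcs backwards has length $\ell+2b$. It has length $\ell$ only if it is a directed path of $D$.
\end{proof}

\paragraph{Summary.}
Lemmas~\ref{lem:impl}, \ref{lem:size} and~\ref{lem:distance} give the following.

\begin{corollary}\label{cor:embed}
For every $\eta\in(0,1]$ there is a constant $K$ such that the following holds for all large $k$. Given a circuit of depth $h\ge 1$ over an alphabet of size $k$, with $(\log k)^{Kh}\le k$, and a value $y^*$, one can construct an unweighted undirected graph $G$ on at most $k^{1+\eta}$ vertices, two vertices $s,t$, and an integer $\ell\le(\log k)^{Kh}$, such that
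\[
d_G(s,t)=\ell\ \text{ if the circuit has value }y^*,\qquad d_G(s,t)\ge\ell+2\ \text{ otherwise.}
\]
The construction takes $O(1)$ rounds with $\poly(k)$ machines of memory $O(k)$.
\end{corollary}

\section{Evaluating Circuits}\label{sec:circuits}

Fix $\delta\in(0,1]$, set $\eta=\delta/4$, and let $K$ be given by Corollary~\ref{cor:embed}. Let $\mathcal A$ be an algorithm that computes a $(1+\epsilon)$-approximation of the $s$-$t$ distance in $T(n)$ rounds, with $\poly(n)$ machines of memory $O(n^{2-\delta})$. Here $\epsilon=\epsilon(n)\ge0$.

\begin{lemma}\label{lem:eval}
Suppose that $k^{1+\eta}\le n=O(k^{1+\eta})$ and $(\log k)^{Kh}\le\min\{k,1/\epsilon(n)\}$. Then $\poly(k)$ circuits of depth $h$ over an alphabet of size $k$ can be evaluated w.h.p.\ in $O(T(n))$ rounds, with $\poly(k)$ machines of memory $O(k^{2-\delta/2})$.
\end{lemma}

\begin{proof}
For every circuit and each of the $k$ candidates $y^*$, build the graph of Corollary~\ref{cor:embed}. Add isolated vertices until it has $n$ vertices. Since $\epsilon\ell\le1$, a $(1+\epsilon)$-approximation of $d_G(s,t)$ is at most $\ell+1$ if and only if the circuit has value $y^*$.

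Run $\Theta(\log k)$ independent copies of $\mathcal A$ on each graph, all in parallel and on disjoint sets of machines. Sorting and prefix sums deliver the inputs in $O(1)$ rounds. For each graph, take the majority answer. By a Chernoff bound and a union bound, all majorities are correct w.h.p., and they identify the value of every circuit.

There are $\poly(k)$ copies of $\mathcal A$. Each of their machines needs memory $O(n^{2-\delta})=O(k^{2-\delta/2})$, because $(1+\delta/4)(2-\delta)\le2-\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Apply Lemma~\ref{lem:eval} with $\epsilon=0$, $n=\lceil k^{1+\delta/4}\rceil$ and $h=\lfloor\log k/(K\log\log k)\rfloor$.
\end{proof}

\begin{corollary}\label{cor:compose}
Under the assumptions of Lemma~\ref{lem:eval}, let $F_1,\dots,F_h:[k]^2\to[k]^2$ be given as distributed tables. The table of $F_h\circ\dots\circ F_1$ can be computed w.h.p.\ within the same bounds.
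\end{corollary}

\begin{proof}
For each point of $[k]^2$, take two inputs that hold its coordinates, followed by $h$ levels of two gates each. Both gates of level $j$ read the two nodes of level $j-1$. Their tables are the two coordinates of $F_j$. Choosing either gate of level $h$ as the output gives $2k^2$ circuits of depth $h$ in total. Their values form the required table.
\end{proof}

\section{From Cycles to Distances}\label{sec:cycles}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An exact algorithm is also a $(1+1/n)$-approximation, so it suffices to prove the second statement. Let $\mathcal A$, $T$, $\eta$ and $K$ be as in Section~\ref{sec:circuits}, with $1/n\le\epsilon(n)\le1/\log^2n$. We use $\mathcal A$ to solve the cycle problem on $N$ vertices, for large even $N$.

\medskip\noindent\textbf{Parameters.}
Set
\[
k=\lceil\sqrt{2N}\rceil,\qquad n=\big\lceil(8N)^{(1+\eta)/2}\big\rceil,\qquad
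\rho=\frac{\log(1/\epsilon(n))}{\log\log n},\qquad h=\Big\lfloor\frac{\rho}{2K}\Big\rfloor .
\]
Then $k^{1+\eta}\le n=O(k^{1+\eta})$, and $\sqrt n\le k\le n$. Moreover,
\[
(\log k)^{Kh}\le(\log n)^{\rho/2}=\epsilon^{-1/2}\le\min\{k,1/\epsilon\}.
\]
If $h<2$, then $\rho<4K$, and the claimed bound for this $n$ follows from $T(n)\ge1$. For such $N$ we solve the cycle problem by ordinary pointer jumping. From now on $h\ge2$, and Corollary~\ref{cor:compose} applies.

\medskip\noindent\textbf{The permutation.}
Replace each edge of the input by its two orientations, and number the resulting $2N$ arcs. Let $\sigma$ map the arc $(u,v)$ to the arc $(v,w)$, where $w$ is the neighbor of $v$ other than $u$. The table of $\sigma$ is computed in $O(1)$ rounds by sorting.

If the input is one cycle, then all orbits of $\sigma$ have length $N$. Otherwise they all have length $N/2$. Hence, for any fixed arc $e$, the input consists of two cycles if and only if $\sigma^{N/2}(e)=e$. Since $2N\le k^2$, we may view $\sigma$ as a permutation of $[k]^2$ that fixes the unused points.

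\medskip\noindent\textbf{Powering.}
Write $N/2=\sum_{j=0}^{J-1}b_jh^j$ with $0\le b_j<h$ and $J=O(\log N/\log h)$. Start with $\sigma_0=\sigma$, and let $\pi_0$ be the identity. In stage $j=0,\dots,J-1$, compute the tables of
\[
\sigma_{j+1}=\sigma_j^{\,h}\qquad\text{and}\qquad\pi_{j+1}=\sigma_j^{\,b_j}\circ\pi_j .
\]
Each is a composition of at most $h$ known maps, which we pad with identities. By Corollary~\ref{cor:compose}, a stage takes $O(T(n))$ rounds, and all stages succeed w.h.p. By induction $\sigma_j=\sigma^{h^j}$, and so $\pi_J=\sigma^{N/2}$. One entry of $\pi_J$ now decides the instance.

\medskip\noindent\textbf{Round complexity.}
The algorithm takes $O(T(n)\log N/\log h)$ rounds. It uses $\poly(N)$ machines of memory $O(k^{2-\delta/2})=O(N^{1-\delta/4})$. Conjecture~\ref{conj}, with $\gamma=1-\delta/4$, gives $T(n)=\Omega(\log h)$. Since $h\ge\max\{2,\rho/(4K)\}$, this is $\Omega(\log\rho)$.

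Finally, $(1+\eta)/2<1$. Hence $n$ takes every sufficiently large integer value as $N$ ranges over the even integers, and the bound holds for all large $n$.
\end{proof}

\section{Applications}\label{sec:apps}

We now prove Theorem~\ref{thm:apps}, first for MPC and then for the Congested Clique.

\subsection{Reachability, Matching and Singularity}

Item 1 is Theorem~\ref{thm:main}. In Lemma~\ref{lem:eval}, the algorithm $\mathcal A$ serves only to decide whether $s$ reaches $t$ in the padded graph $D$. This graph is acyclic, and by Lemma~\ref{lem:distance} it has at most one path from $s$ to $t$. So the proof in Section~\ref{sec:cycles}, with the parameters for $\epsilon=1/n$, applies to any algorithm that decides this question. This gives item 2.

The other items follow from standard reductions. Each takes $O(1)$ rounds and at most doubles the number of vertices.

\paragraph{Acyclicity and Strong Connectivity.}
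Adding the arc $(t,s)$ to $D$ creates a cycle if and only if $s$ reaches $t$. Next, add to $D$ the arcs $(v,s)$ for all $v\neq s$ and $(t,v)$ for all $v\neq t$. A simple path from $s$ to $t$ cannot use a new arc. Hence the resulting graph is strongly connected if and only if $s$ reaches $t$ in $D$.

\paragraph{Bipartite Perfect Matching.}
Create a left vertex $v^-$ for each $v\ne t$, and a right vertex $v^+$ for each $v\ne s$. Add the edge $\{u^-,v^+\}$ for every arc $(u,v)$ of $D$, and the edge $\{v^-,v^+\}$ for every $v\notin\{s,t\}$.

A path from $s$ to $t$ gives a perfect matching, in which the two copies of each vertex off the path are matched together. Conversely, a perfect matching defines a bijection $f:V(D)\setminus\{t\}\to V(D)\setminus\{s\}$. The sequence $s,f(s),f(f(s)),\dots$ has no repetition, since $f$ is injective and $s$ has no preimage. So it ends at $t$, and all its steps are arcs of $D$.

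\paragraph{Singularity.}
Let $M$ be the adjacency matrix of $D$, and let $e_s,e_t$ be the unit vectors of $s$ and $t$. Since $M$ is nilpotent, $\det(I-M)=1$ and $(I-M)^{-1}=\sum_{j\ge0}M^j$. By the matrix determinant lemma,
\[
\det\big(I-M-e_te_s^{\top}\big)=1-e_s^{\top}(I-M)^{-1}e_t=1-\#\{\text{paths from $s$ to $t$}\}.
\]
Over every field, this is $0$ if $s$ reaches $t$ and $1$ otherwise. The matrix has entries in $\{0,\pm1\}$.

\subsection{The Congested Clique}

Consider a $T(n)$-round Congested Clique algorithm for one of these problems, with messages of $n^{1-\delta}$ bits. Each processor initially knows its incident edges, or its row of the matrix. We only need to consider those $n$ with $T(n)\le\log n$.

Assign one MPC machine to each processor, and deliver its input by sorting. The machine stores this input and all messages that the processor has sent or received. This takes $O(n^{2-\delta}\log n)=O(n^{2-\delta/2})$ words. In each round, the machine draws the processor's next messages from their distribution conditioned on the stored history. This simulates the algorithm in $T(n)+O(1)$ MPC rounds. The MPC lower bound, applied with $\delta/2$, gives $T(n)=\Omega(\log\log n)$. This completes the proof of Theorem~\ref{thm:apps}.

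\begin{thebibliography}{CDMV26}\small

\bibitem[AR20]{AR20} S.~Assadi and R.~Raz. Near-quadratic lower bounds for two-pass graph streaming algorithms. In \emph{FOCS}, 2020.

\bibitem[BC92]{BC92} M.~Ben-Or and R.~Cleve. Computing algebraic formulas using a constant number of registers. \emph{SIAM J. Comput.}, 21(1), 1992.

\bibitem[BCC$^+$24]{BCC24} H.~D.~Bui, S.~Chandra, Y.-J.~Chang, M.~Dory, and D.~Leitersdorf. Improved all-pairs approximate shortest paths in congested clique. In \emph{PODC}, 2024. arXiv:2405.02695.

\bibitem[BCK$^+$14]{BCK14} H.~Buhrman, R.~Cleve, M.~Kouck\'y, B.~Loff, and F.~Speelman. Computing with a full memory: catalytic space. In \emph{STOC}, 2014.

\bibitem[Beh46]{Beh46} F.~A.~Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 32, 1946.

\bibitem[BKS17]{BKS17} P.~Beame, P.~Koutris, and D.~Suciu. Communication steps for parallel query processing. \emph{J. ACM}, 64(6), 2017.

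\bibitem[CDMV26]{CDMV26} K.~Cho, M.~Dory, Y.~Maus, and T.~de~Vos. Deterministic distance approximation in MPC via improved hitting sets. arXiv:2606.03674, 2026.

\bibitem[CKP$^+$21]{CKP21} L.~Chen, G.~Kol, D.~Paramonov, R.~R.~Saxena, Z.~Song, and H.~Yu. Almost optimal super-constant-pass streaming lower bounds for reachability. In \emph{STOC}, 2021.

\bibitem[CM24]{CM24} J.~Cook and I.~Mertz. Tree evaluation is in space $O(\log n\cdot\log\log n)$. In \emph{STOC}, 2024.

\bibitem[CMW$^+$12]{CMW12} S.~Cook, P.~McKenzie, D.~Wehr, M.~Braverman, and R.~Santhanam. Pebbles and branching programs for tree evaluation. \emph{ACM Trans. Comput. Theory}, 3(2), 2012.

\bibitem[CQ26]{CQ26} Y.-J.~Chang and S.~Quek. Improved massively parallel shortest path computation. arXiv:2610.16787, 2026.

\bibitem[DKO14]{DKO14} A.~Drucker, F.~Kuhn, and R.~Oshman. On the power of the congested clique model. In \emph{PODC}, 2014.

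\bibitem[DM24]{DM24} M.~Dory and S.~Matar. Massively parallel algorithms for approximate shortest paths. In \emph{SPAA}, 2024. arXiv:2412.06952.

\bibitem[FHO22]{FHO22} O.~Fischer, A.~Horowitz, and R.~Oshman. Massively parallel computation in a heterogeneous regime. In \emph{PODC}, 2022.

\bibitem[GKU19]{GKU19} M.~Ghaffari, F.~Kuhn, and J.~Uitto. Conditional hardness results for massively parallel computation from distributed lower bounds. In \emph{FOCS}, 2019.

\bibitem[GSZ11]{GSZ11} M.~T.~Goodrich, N.~Sitchinava, and Q.~Zhang. Sorting, searching, and simulation in the MapReduce framework. In \emph{ISAAC}, 2011.

\bibitem[HLSS19]{HLSS19} M.~Hajiaghayi, S.~Lattanzi, S.~Seddighin, and C.~Stein. MapReduce meets fine-grained complexity: MapReduce algorithms for APSP, matrix multiplication, 3-SUM, and beyond. arXiv:1905.01748, 2019.

\bibitem[KS18]{KS18} J.~H.~Korhonen and J.~Suomela. Towards a complexity theory for the congested clique. In \emph{SPAA}, 2018.

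\bibitem[KSV10]{KSV10} H.~Karloff, S.~Suri, and S.~Vassilvitskii. A model of computation for MapReduce. In \emph{SODA}, 2010.

\bibitem[NS22]{NS22} D.~Nanongkai and M.~Scquizzato. Equivalence classes and conditional hardness in massively parallel computations. \emph{Distributed Computing}, 35, 2022.

\bibitem[RS78]{RS78} I.~Z.~Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. \emph{Colloq. Math. Soc. J\'anos Bolyai}, 18, 1978.

\bibitem[RVW18]{RVW18} T.~Roughgarden, S.~Vassilvitskii, and J.~R.~Wang. Shuffles and circuits (on lower bounds for modern parallel computation). \emph{J. ACM}, 65(6), 2018.

\end{thebibliography}

\end{document}
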